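# Entire minimal graphs of arbitrarily high order of growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge2$ we construct an entire solution of the minimal surface equation on $\mathbb R^{8k}$ whose order of growth is at least $(8k-1)/7$. Hence no power of $|x|$ bounds the growth of entire minimal graphs in all dimensions. More generally, if an area-minimizing hypercone $\mathbf C$ has a strict subcalibration, then $\mathbf C\times\mathbb R$ is the blow-down of an entire minimal graph. The cone need not be symmetric, and its singularities need not be isolated.

## 1. Introduction

Let $u:\mathbb R^n\to\mathbb R$ be a non-affine solution of
$$\operatorname{div}\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}=0. \tag{1}$$
By work of Fleming and De Giorgi, every blow-down of its graph is a cylinder $\mathbf C\times\mathbb R$ over a singular area-minimizing hypercone $\mathbf C\subset\mathbb R^n$; see [G]. Two basic problems are to decide how fast $u$ can grow and which cones occur. We say that $u$ has *order* $\mu$ if $\max_{|x|\le R}|u|$ is comparable to $R^\mu$ for large $R$.

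### Previous results

Bombieri, De Giorgi and Giusti [BDG] constructed entire graphs over the Simons cones. Simon [S2] did so for a class of cones with an isolated singularity, including the strictly minimizing isoparametric cones. The orders of the isoparametric examples are at most $7$, the value for quartic cones in $\mathbb R^{16}$. It is a long-standing conjecture that every entire solution has polynomial growth [BG, S2]. See [M] for a survey.

We know of no earlier example of order greater than $7$. In all earlier examples known to us, $\mathbf C$ has an isolated singularity, up to a Euclidean factor.

Cui [C] recently proved that many algebraic cones with non-isolated singularities minimize area. These include most of Tkachev's Clifford cubics [T] and the octonionic cones below. Wang [W] showed that every minimizing hypercone has smooth one-sided minimizing approximations. Neither result produces entire graphs.

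### New results

Let $\mathbb O=\mathbb R^8$ be the octonions, and put
$$f_k(x_1,\dots,x_k)=\operatorname{Re}\big((\cdots(x_1x_2)\cdots)x_k\big),\qquad x\in\mathbb O^k.$$

**Theorem A.** *For every $k\ge2$ there is an entire solution of (1) on $\mathbb R^{8k}$ with blow-down $\{f_k=0\}\times\mathbb R$ and order $\mu_k$, where*
$$\frac{8k-1}{7}\le\mu_k\le 2k-1 .$$

Adding dummy variables gives a solution of order at least $(n-8)/7$ on every $\mathbb R^n$, $n\ge16$. So the dimension-free form of the polynomial growth conjecture is false, and any exponent valid in dimension $n$ must grow at least linearly with $n$. We do not settle the conjecture in a fixed dimension. For $k\ge3$, the singular set of $\{f_k=0\}$ is a union of $\binom k2$ subspaces and is not itself a subspace.

Theorem A follows from a general existence theorem. Let $\mathbf C=\partial E\subset\mathbb R^n$ be a singular area-minimizing hypercone with singular set $Z$, and let $d=\operatorname{dist}(\cdot,Z)$.

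**Definition.** A *strict subcalibration* of $\mathbf C$ is a continuous function $F$, positively homogeneous of some degree $\kappa>1$ and smooth off $Z$, with $E=\{F>0\}$ and $\mathbf C=\{F=0\}$. We require constants $c,C_j>0$ and $L\ge1$ such that, off $Z$,
$$|D^jF|\le C_j\,d^{1-j}|\nabla F|\quad(j\ge0),\qquad |\nabla F|\ge c\,d^L\ \text{ for }|x|\le1, \tag{S1}$$
$$F\operatorname{div}\frac{\nabla F}{|\nabla F|}\ \ge\ \frac{c\,F^2}{d^2|\nabla F|}. \tag{S2}$$

Let $\Sigma=(\mathbf C\setminus Z)\cap S^{n-1}$, and let $A$ be the second fundamental form. Let $\gamma$ be the smaller root of
$$\gamma(n-3-\gamma)=\sup\Big\{\int_\Sigma |A|^2\phi^2-|\nabla\phi|^2:\ \phi\in C_c^\infty(\Sigma),\ \int_\Sigma\phi^2=1\Big\}.$$

**Theorem B.** *If $\mathbf C$ has a strict subcalibration, then there is an entire solution of (1) on $\mathbb R^n$ of order $\mu=1+\gamma$ whose unique blow-down is $\mathbf C\times\mathbb R$.*

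**Theorem C.** *The following cones have strict subcalibrations, so Theorem B applies to them:*

1. *the cones $\{f_k=0\}$, $k\ge2$;*
2. *the Clifford cubic cones $\{\sum_{i=0}^q z_i\langle A_iy,y\rangle=0\}$, for every symmetric Clifford system $A_0,\dots,A_q$ with $q$ larger than an absolute constant;*
3. *every strictly minimizing, strictly stable hypercone with an isolated singularity.*

Part 3 overlaps with [S2]. It requires no symmetry and no condition on the higher eigenvalues of the link.

### Method

The algebraic input is the composition of quadratic forms, which gives closed identities for the derivatives of the defining polynomial $f$. For the Clifford cubics these are identities of Tkachev [T]. We use such identities, in every degree, to show that $f|\nabla f|$ is a barrier that stays strict up to the singular set. The cubic $f_3$ is itself of Clifford type.

Subcalibrations come from [BDG, DP]. Cui [C] found one of degree $2k-1$ for $f_k$. We need the quantitative form (S2), and we prove it directly. The use of barriers to prevent concentration at a singular set follows [Sz, ES], where the cones are cylindrical.

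The analytic step is to show that rescaling acts compactly on a space of Jacobi fields. A Lyapunov–Perron argument then selects Dirichlet solutions that follow one Jacobi field through arbitrarily many scales.

## 2. Standard facts

"Minimizing" means locally perimeter minimizing, and we use open representatives of minimizing sets. We use the following results.

* **(F1)** [G] Minimizing sets are compact in $L^1_{\rm loc}$. Along a convergent sequence, the closures and boundaries converge locally in Hausdorff distance. Suppose that in a ball a minimizing set agrees with a half-space outside a sufficiently thin slab. Then its boundary is a smooth graph, with estimates, in the ball of half the radius. A boundary point touched from one side by a smooth hypersurface is regular.
* **(F2)** [G] On a ball, (1) has a unique solution for any continuous boundary data. It depends continuously on the data in the sup norm, and its subgraph is minimizing. Locally bounded sequences of solutions subconverge smoothly.
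* **(F3)** [BG, S1] The regular part of an entire minimizing boundary is connected. A positive superharmonic function on it is bounded away from zero on bounded sets.
* **(F4)** [S1] The boundaries of two nested entire minimizing sets are equal or disjoint.

In Sections 3–5 we fix $\mathbf C$ and $F$. The constants $c,C>0$ depend only on them unless stated otherwise.

## 3. Barriers and Jacobi fields

Write $X=(x,t)\in\mathbb R^n\times\mathbb R$, and regard functions of $x$ as functions of $X$. Put
$$\Gamma=(\mathbf C\setminus Z)\times\mathbb R,\qquad J=\Delta_\Gamma+|A|^2,\qquad \eta=1/|\nabla F|,\qquad Q_r=\{|x|<r\}\times\mathbb R .$$
A Jacobi field is a solution of $Jw=0$. Let $\varrho$ be a Whitney regularized distance to $Z$, with $cd\le\varrho\le d/4$ and $|D^j\varrho|\le C_j\varrho^{1-j}$. By (S1), $\Gamma$ has bounded geometry at scale $\varrho$, and $|D^j\eta|\le C_j\eta\varrho^{-j}$.

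Call a positive function $\varphi$ *slow* at a point if, at that point,
$$\varrho|\nabla\log\varphi|+\varrho^2|D^2\log\varphi|\le\delta_0. \tag{2}$$

**Lemma 1.** *If $\delta_0>0$ is small enough, the following hold.*

*(i) $J(\varphi\eta)\le-c\,\varphi\eta/\varrho^2$ at points of $\Gamma$ where $\varphi$ is slow.*

*(ii) Let $M$ be a minimizing boundary in an open set. If $(F/\varphi)|_M$ has a positive local maximum or a negative local minimum at $X$, then $\varphi$ is not slow at $X$.*

*Proof.* The level sets $\{F=s\}$ move with normal speed $\eta$, so the derivative of their mean curvature at $s=0$ is $-J\eta$. Thus (S2) gives $J\eta\le-c\eta/\varrho^2$. The other terms of $J(\varphi\eta)$ are bounded by $C\delta_0\varphi\eta/\varrho^2$. This proves (i).

For (ii), put $s=F(X)/\varphi(X)$ and $g=F-s\varphi$. If $\varphi$ is slow at $X$, then at $X$ we have $|s\nabla\varphi|\le\delta_0|F|/\varrho$ and $|sD^2\varphi|\le2\delta_0|F|/\varrho^2$. By (S1), $\nabla g\neq0$ and
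$$\Big|\operatorname{div}\frac{\nabla g}{|\nabla g|}-\operatorname{div}\frac{\nabla F}{|\nabla F|}\Big|\le \frac{C\delta_0|F|}{\varrho^2|\nabla F|}.$$
By (F1), $M$ is regular at $X$ and tangent to $\{g=0\}$. Hence $\Delta_Mg=|\nabla g|\operatorname{div}(\nabla g/|\nabla g|)$ at $X$. By (S2) this has the strict sign of $F(X)$, which is impossible at the given extremum. ∎

Put
$$\Phi=\cosh\delta t,\qquad m=\varrho/\Phi,\qquad \omega=\eta\Phi,\qquad \hat\omega=\omega\, m^{-\delta}.$$
Here $\delta\in(0,\frac14)$ is fixed so small that all functions $\Phi^s\varrho^{s'}$ with $0\le s\le2$ and $|s'|\le2\delta$ satisfy (2) on $Q_4$, with $\delta_0/2$ in place of $\delta_0$. The sets $\{m\ge\tau\}\cap\overline{Q_r}$ are compact for $\tau>0$. On $Q_4$ we have
$$m\le1,\qquad \omega/\varrho\le Cm^{-L-1}. \tag{3}$$

**Maximum principle.** Let $\Omega\subset Q_2$ be open and let $w$ be continuous on $\Gamma\cap\overline\Omega$. Suppose that $Jw\ge0$ and $w\le C\hat\omega$ in $\Gamma\cap\Omega$, and that $w\le0$ on $\Gamma\cap\partial\Omega$. Then $w\le0$. Otherwise $w/(\omega m^{-2\delta})$ would attain a positive interior maximum, contradicting Lemma 1(i).

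**Dirichlet problem.** Let $g$ be smooth on $\Gamma\cap\partial Q_1$ with $|g|\le a\omega$. Exhaustion with the barriers $\pm a\omega$ gives a unique Jacobi field $\mathcal Pg$ on $\Gamma\cap Q_1$ with boundary values $g$ and $|\mathcal Pg|\le a\omega$. Schauder estimates at scale $\varrho$ give
$$|\nabla^jg|\le a\omega\varrho^{-j}\ \ (j\le3)\quad\Longrightarrow\quad|\nabla^j\mathcal Pg|\le Ca\omega\varrho^{-j}\ \ (j\le2). \tag{4}$$

**Lemma 2.** *We have $0<\gamma\le\kappa-1$. There is a positive Jacobi field $\psi$ on $\mathbf C\setminus Z$, homogeneous of degree $-\gamma$, with $\psi\le C\eta$ for $|x|\le4$.*

*Proof.* For $r=|x|$ and a function $\phi$ on $\Sigma$,
$$J(r^{-s}\phi)=r^{-s-2}\big(\Delta_\Sigma+|A|^2-s(n-3-s)\big)\phi .$$
Exhaust the connected manifold $\Sigma$ by smooth compact connected domains $\Sigma_j$. Let $\ell_j$ be the top Dirichlet eigenvalue of $\Delta_\Sigma+|A|^2$ on $\Sigma_j$. Let $\phi_j>0$ be its eigenfunction, normalized to equal $1$ at a fixed point.

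Since $\eta$ is a positive supersolution of degree $1-\kappa$, we have $\ell_j\le(\kappa-1)(n-2-\kappa)$. So the smaller root $\gamma_j$ of $s(n-3-s)=\ell_j$ exists, and $\gamma_j\uparrow\gamma\le\kappa-1$.

At a maximum point of $\phi_j/\eta$ on $\Sigma_j$, the Jacobi field $r^{-\gamma_j}\phi_j$ touches a positive multiple of $r^{\kappa-1-\gamma_j}\eta$ from below. By Lemma 1(i), $r^{\kappa-1-\gamma_j}$ is not slow there, so $\varrho\ge c$ at that point. Harnack's inequality on the compact set $\Sigma\cap\{\varrho\ge c\}$ now gives $\phi_j\le C\eta$ for large $j$. A subsequential limit of $r^{-\gamma_j}\phi_j$ is the required $\psi$.

Since $\psi$ is superharmonic, (F3) gives $\gamma\ge0$. If $\gamma=0$, then (F3) and the strong maximum principle, applied to $\psi-\inf\psi$, show that $\psi$ is constant. Then $A=0$ and $\mathbf C$ is a hyperplane, which is excluded. ∎

**Lemma 3.** *If $Jw\ge0$ and $w\le\hat\omega$ on $\Gamma\cap Q_1$, then $w\le C\Phi^{1+\delta}\psi$ on $\Gamma\cap Q_{1/2}$.*

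*Proof.* Let $\hat\eta=\eta\varrho^{-\delta}$. By translating in $t$, it suffices to show that $w\le\hat\eta$ on $\Gamma\cap\{|X|<1\}$ implies $w\le C\psi$ on $\Gamma\cap\{|X|<\frac12\}$.

Put $b=(|X|^2-\frac14)_+$ and $p=2L+2$. By Lemma 1(i),
$$J(b^p\hat\eta)\le\hat\eta\, b^{p-2}\big(-cb^2/\varrho^2+Cb/\varrho+C\big)\le C\hat\eta\varrho^{p-2},$$
because the bracket is bounded above and is negative unless $b\le C\varrho$.

The function $h=\psi\hat\eta/(\psi+\hat\eta)$ is concave and homogeneous of degree one in $(\psi,\hat\eta)$. Also $\psi\ge c$ by (F3), and $\hat\eta\le C\varrho^{-L-1}$. Therefore
$$Jh\le\Big(\frac{\psi}{\psi+\hat\eta}\Big)^2J\hat\eta\le-c\,\hat\eta\varrho^{p-2}.$$
For suitable $C_1,C_2$, the function $C_1(b^p\hat\eta+C_2h)$ is thus a supersolution that dominates $\hat\eta$ on $|X|=\frac34$. By the maximum principle it dominates $w$ for $|X|<\frac34$. For $|X|<\frac12$ it is at most $C_1C_2\psi$. ∎

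Let $\mathcal X$ be the Banach space of Jacobi fields on $\Gamma\cap Q_1$ with $\|w\|=\sup|w|/\hat\omega<\infty$. Define
$$Tw(X)=4w(X/4).$$
Recall that $\mu=1+\gamma$. Since $\Phi(t/4)^2\le\Phi(t)$, Lemmas 2 and 3 give, for $j\ge1$,
$$|T^jw|\le C4^{\mu j}\|w\|\,\omega,\qquad\text{and hence}\qquad\|T^j\|\le C4^{\mu j}. \tag{5}$$
The operator $T$ is **compact**. Indeed, interior estimates give compactness on each set $\{m\ge\tau\}$, and on its complement (5) gives $|Tw|\le C\tau^\delta\|w\|\hat\omega$.

Finally, $\psi$ and $t\psi$ belong to $\mathcal X$, and
$$T\psi=4^\mu\psi,\qquad T(t\psi)=4^\gamma\,t\psi .$$

## 4. Approximation by Jacobi fields

Let $\nu=\nabla F/|\nabla F|$. For $Y=(x,t)\in\Gamma$ and $|y|\le c_0\varrho(Y)$, put
$$\Psi(Y,y)=\Big(x\cos\frac y{|x|}+|x|\,\nu\sin\frac y{|x|},\ t\Big).$$
This map preserves $|x|$ and $t$, and it commutes with dilations. By (S1), for small $c_0$ it parametrizes a neighbourhood of $\Gamma$, which we call the *tube*. The tube contains all points off $Z\times\mathbb R$ with $|F|\le c\varrho|\nabla F|$. In the tube,
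$$F(\Psi(Y,y))=\frac{y}{\eta(Y)}\big(1+O(|y|/\varrho)\big). \tag{6}$$
If $|v|+\varrho|\nabla v|+\varrho^2|\nabla^2v|\le h\le c\varrho$ at $Y$, then the graph $y=v$ has mean curvature
$$-Jv+O(h^2/\varrho^3) \tag{7}$$
over $Y$. Here mean curvature is the divergence of the unit normal pointing towards increasing $y$.

Put $\theta=\delta/(4L+4)$ and $\tau(a)=a^{1/(2L+2)}$. By (3),
$$\tau(a)^\delta=a^{2\theta},\qquad a\omega/\varrho\le Ca^{1/2}\ \text{ on }Q_4\cap\{m\ge\tau(a)/4\}. \tag{8}$$

A set $U$ is **$a$-flat** in $Q_r$ if it is minimizing in $Q_r$, contains $Q_r\cap\{F>a\Phi\}$, and is disjoint from $Q_r\cap\{F<-a\Phi\}$. In that case $|y|\le Ca\omega$ at the points of $\partial U\cap Q_r$ in the tube.

The set $U$ is **$a$-close** to $w\in\mathcal X$ if it is $a$-flat in $Q_1$ and
$$|y-w(Y)|\le a^{1+\theta}\hat\omega(Y)\qquad\text{whenever }\Psi(Y,y)\in\partial U\cap Q_1 .$$

**Lemma 4.** *Let $U$ be $a$-flat in $Q_1$, and let $M$ be the closure of $\partial U\cap Q_1$. Let $g$ be smooth on $\Gamma\cap\partial Q_1$, with $|\nabla^jg|\le C_1a\omega\varrho^{-j}$ for $j\le3$. Suppose that*
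$$|y-g(Y)|\le C_1a^{1+2\theta}\omega(Y)\quad\text{whenever }\Psi(Y,y)\in M\cap\partial Q_1\text{ and }m(Y)\ge\tau(a).$$
*If $a$ is small enough, depending on $C_1$, then $U$ is $a$-close to $\mathcal Pg$.*

*Proof.* Put $w=\mathcal Pg$. Let $s$ be the supremum of $(y-w(Y))/\hat\omega(Y)$ over the points of $M$ in the tube. Points with $m(Y)\le\tau(a)$ and points on $\partial Q_1$ contribute at most $Ca^{1+2\theta}$.

Suppose $s>a^{1+\theta}$. Then $s$ is attained at a point with $Y\in Q_1$ and $m(Y)>\tau(a)$. By (8), this point is interior to the tube. There $M$ touches the graph of $v=w+s\hat\omega$ from below, and $s\hat\omega\le Ca\omega$. By (4), (7), (8) and Lemma 1(i), the mean curvature of this graph is at least
$$(cs-Ca^{3/2})\,\hat\omega/\varrho^2>0 .$$
This contradicts the minimality of $M$, as in Lemma 1(ii). The lower bound is proved in the same way. ∎

**Lemma 5.** *There are $a_*,K_0>0$ with the following property. Suppose that $a\le a_*$, that $U$ is $a$-close to $w$, and that $\|w\|\le a/K_0$. Let $a\le a'\le4^\mu a$. Then $4U$ is $a'$-close to some $w'\in\mathcal X$ with*
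$$\|w'-Tw\|\le Ca^{1+\theta}.$$
*For fixed $a'$, the field $w'$ depends only on $U$, and continuously so in $L^1_{\rm loc}$.*

*Proof. Step 1: $4U$ is $a$-flat in $Q_2$.* Put $b=\|w\|+a^{1+\theta}$. On $\partial U\cap Q_1$ we have
$$|F|\le Cb\,\Phi m^{-\delta}.$$
In the tube this follows from (6). Outside the tube, $c\varrho^{L+1}\le|F|\le a\Phi$, so $m\le\tau(a)$ and the bound follows from (8).

On $\partial U\cap Q_1$, the function $|F|(1-|x|^2)\Phi^{-1-\delta}$ tends to zero as $|x|\to1$ or $|t|\to\infty$. At a positive maximum, Lemma 1(ii) shows that $\Phi^{1+\delta}/(1-|x|^2)$ is not slow. Hence $1-|x|^2\le C\varrho$ there, and the maximum is at most $Cb\varrho^{1-\delta}\le Cb$. After rescaling,
$$|F|\le Cb\,\Phi\le a\Phi\qquad\text{on }\partial(4U)\cap Q_2,$$
provided $K_0$ is large and $a_*$ is small.

It remains to identify the two sides. At a critical point of $F|_{S^{n-1}}$ with $F\ne0$ we have $|\nabla F|=\kappa|F|$. So (S1) gives $d\ge c$ there, and then $|F|\ge c$. Starting from any point of $Q_2\cap\{|F|>a\Phi\}$, move to $t=0$, then radially out to a sphere of radius at least $1$, and then maximize $|F|$ on the relevant component of that sphere. This shows that every component of $Q_2\cap\{|F|>a\Phi\}$ contains a point with $t=0$ and $|F|\ge c$. Since $4U$ is already $4^\kappa a$-flat in $Q_2$, each component lies on the correct side.

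*Step 2: construction of $w'$.* Put $\tau=\tau(a')$. By (8) and (F1) at scale $\varrho$, the part of $\partial(4U)$ in the tube over $\Gamma\cap Q_{3/2}\cap\{m\ge\tau/4\}$ is a single graph $y=v$. Estimates for the difference of two minimal graphs give $|\nabla^jv|\le Ca\omega\varrho^{-j}$ for $j\le3$.

Fix a smooth cutoff $\chi$ with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. Put
$$w'=\mathcal P\big(\chi(m/\tau)v\big).$$
This depends continuously on $U$. By Lemma 4, $4U$ is $a'$-close to $w'$.

Where $m\ge\tau$, both $w'$ and $Tw$ are within $Ca^{1+\theta}\hat\omega$ of $v$. Where $m<\tau$, (5) and (8) give $|w'|+|Tw|\le Ca\omega\le Ca^{1+\theta}\hat\omega$. ∎

## 5. Proof of Theorem B

Put $\lambda=4^\gamma>1$. Since $T$ is compact, we can choose $\Lambda\in(\lambda,\lambda^{1+\theta})$ so that $T$ has no spectrum in $\lambda<|z|\le\Lambda$. Let $\Pi$ be the real spectral projection for $|z|>\Lambda$. Its range $V$ is finite-dimensional, and for $j\ge0$,
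$$\|T^j(I-\Pi)\|\le C\Lambda^j,\qquad\|T^{-j}\Pi\|\le C\Lambda^{-j}. \tag{9}$$

Each $\zeta\in V$ lies in the range of $T$. So it is smooth up to $\Gamma\cap\partial Q_1$, and $|\zeta|\le C\|\zeta\|\omega$. The maximum principle gives
$$\|\zeta-\mathcal P(\chi(m/\tau)\zeta)\|\le C\tau^\delta\|\zeta\|.$$
Thus $\Pi\mathcal P$ maps $C_c^\infty(\Gamma\cap\partial Q_1)$ onto a dense subspace of $V$, hence onto $V$. Fix a linear map $\zeta\mapsto g_\zeta\in C_c^\infty(\Gamma\cap\partial Q_1)$ with $\Pi\mathcal Pg_\zeta=\zeta$.

### 5.1. Solutions on large balls

**Proposition 6.** *There are $\varepsilon,K>0$ such that for every integer $N\ge1$ there is a solution $u_N$ of (1) on $\{|x|<4^N\}$ whose subgraph $U^N$ has the following property. For $0\le i\le N$, the set $4^{-i}U^N$ is $K\varepsilon\lambda^{-i}$-close to some $w\in\mathcal X$ with*
$$\|w-\varepsilon\lambda^{-i}t\psi\|\le C\varepsilon^{1+\theta}\Lambda^{-i}. \tag{10}$$

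*Proof.* We choose a large $K\ge K_0(\|\psi\|+\|t\psi\|+2)$, then a large $K_1$, and then a small $\varepsilon$, all independently of $N$. Put
$$\varepsilon_j=\varepsilon\lambda^{j-N},\qquad a_j=K\varepsilon_j,\qquad D=\{\zeta\in V:\|\zeta\|\le K_1\varepsilon^{1+\theta}\Lambda^{-N}\}.$$
For $\zeta\in D$ we have $\|\zeta\|\le K_1\varepsilon^\theta\varepsilon_0$, which is small compared with $\varepsilon_0$.

*Step 1: boundary data.* Choose a continuous function $p$ on $S^{n-1}$ with $0<p\le C$ that equals $(\psi/\eta)(Y)$ at tube points $\Psi(Y,y)$ with $\varrho(Y)\ge\tau(a_0)$. Extend $g_\zeta/\eta$, linearly in $\zeta$, to a smooth function $G_\zeta$ on $\partial Q_1$. We take $G_\zeta$ independent of $y$ near $\Gamma$ and supported in a fixed compact subset of the tube.

On that subset $p\ge c$. So the right side of
$$F(x)=\varepsilon_0\,p(x)\,t+G_\zeta(x,t),\qquad |x|=1, \tag{11}$$
is strictly increasing in $t$. Thus (11) defines $t$ as a continuous function of $(x,\zeta)$. Solve (1) on the unit ball with these boundary values, and let $U_\zeta$ be the subgraph. It depends continuously on $\zeta$.

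By Lemma 1(ii), the maximum of $|F|/\Phi$ on the graph is attained on its boundary, where it is at most $C\varepsilon_0\le a_0$. Any point of $Q_1$ with $|F|>a_0\Phi$ can be moved radially to $\partial Q_1$ without meeting the graph, and there (11) determines its side. Hence $U_\zeta$ is $a_0$-flat in $Q_1$.

At boundary points in the tube with $m(Y)\ge\tau(a_0)$, equations (6), (8) and (11) give
$$y=\varepsilon_0t\psi+g_\zeta+O(a_0^{3/2}\omega).$$
Interior estimates give $|\nabla^j\psi|\le C_j\eta\varrho^{-j}$ near $|x|=1$. So Lemma 4 shows that $U_\zeta$ is $a_0$-close to $w_0=\varepsilon_0t\psi+\mathcal Pg_\zeta$.

*Step 2: iteration.* Write $e_j=w_j-\varepsilon_jt\psi$. As long as $\|e_j\|\le2\varepsilon_j$ and $j<N$, Lemma 5 produces $w_{j+1}$ such that $4^{j+1}U_\zeta$ is $a_{j+1}$-close to $w_{j+1}$. It also gives
$$r_j:=e_{j+1}-Te_j,\qquad\|r_j\|\le C\varepsilon_j^{1+\theta}.$$

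Let $\beta:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$\tilde r_j=r_j\prod_{i\le j}\beta(\|e_i\|/\varepsilon_i)$$
where $r_j$ is defined, and $\tilde r_j=0$ elsewhere. Each $\tilde r_j$ is continuous on $D$. Since $\Lambda<\lambda^{1+\theta}$,
$$\sum_{j<N}\Lambda^{-j}\|\tilde r_j\|\le C\varepsilon^{1+\theta}\Lambda^{-N}, \tag{12}$$
with $C$ independent of $K_1$.

*Step 3: choice of $\zeta$.* By (9) and (12), if $K_1$ is large, the map
$$\zeta\longmapsto-\sum_{j<N}T^{-j-1}\Pi\tilde r_j(\zeta)$$
sends $D$ into itself. Take a fixed point $\zeta$, which exists by Brouwer's theorem. Define $\tilde e_0=e_0$ and $\tilde e_{j+1}=T\tilde e_j+\tilde r_j$. Since $\Pi e_0=\zeta$,
$$\tilde e_j=T^j(I-\Pi)e_0+\sum_{i<j}T^{j-i-1}(I-\Pi)\tilde r_i-\sum_{j\le i<N}T^{j-i-1}\Pi\tilde r_i .$$
By (9) and (12),
$$\|\tilde e_j\|\le C\varepsilon^{1+\theta}\Lambda^{j-N}\le C\varepsilon^\theta\varepsilon_j\le\varepsilon_j .$$
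By induction on $j$, all the cutoffs equal $1$ and $e_j=\tilde e_j$ for $0\le j\le N$. Take $U^N=4^NU_\zeta$ and $i=N-j$. ∎

### 5.2. Height estimates

A limit of the $u_N$ could a priori be infinite on an open set. The next proposition excludes this and determines the order.

**Proposition 7.** *There are $t_*,c,C>0$, independent of $N$, such that for $t_*\le t_0\le4^N$ and for each choice of sign,*
$$\sup_{|x|\le ct_0^{1/\mu}}(\pm u_N)\ \le\ t_0\ \le\sup_{|x|\le Ct_0^{1/\mu}}(\pm u_N).$$

*Proof.* We treat the sign $+$. The other case follows by reversing $t$ and $F$ and taking complements. Below, $o(1)$ refers to $t_0\to\infty$ and is uniform in $N$.

*Step 1: iteration about $(0,t_0)$.* Choose $i$ with $s=4^{-i}t_0\in(\frac14,1]$. Put
$$\hat U=4^{-i}\big(U^N-(0,t_0)\big),\qquad b_j=\varepsilon\lambda^{-i}4^{\mu j}.$$
Translation by $s$ changes $\Phi^{1+\delta}$ by a factor less than $2$. By (10) and $\Lambda>\lambda$, the set $\hat U$ is therefore $2Kb_0$-close to a field $\hat w_0$ with
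$$\|\hat w_0-b_0(s+t)\psi\|=o(1)\,b_0 .$$

Apply Lemma 5 repeatedly, with $a'=4^\mu a$. Then $4^j\hat U$ is $2Kb_j$-close to a field $\hat w_j$, and by (5),
$$\|\hat w_j-b_j(s+4^{-j}t)\psi\|\le o(1)\,b_j+C\sum_{l<j}4^{\mu(j-l)}b_l^{1+\theta}\le\big(o(1)+Cb_j^\theta\big)b_j. \tag{13}$$
If $t_0$ is large, this estimate preserves the hypotheses of Lemma 5 as long as $b_j\le b_*$, for a small fixed $b_*$.

Let $j_*$ be the last index with $b_{j_*}\le b_*$, and put $R_*=4^{i-j_*}$. Then $j_*\to\infty$ as $t_0\to\infty$. Since $b_{j_*}=\varepsilon4^iR_*^{-\mu}$, the radius $R_*$ is comparable to $t_0^{1/\mu}$.

The set
$$4^{j_*}\hat U=R_*^{-1}\big(U^N-(0,t_0)\big)$$
is $2Kb_*$-flat in $Q_1$, so it contains a point of $Q_1\cap\{t=0\}$. Thus $u_N>t_0$ somewhere in $\{|x|<R_*\}$. This is the second inequality.

*Step 2: a one-sided limit.* Suppose that the first inequality fails for every choice of $c$ and $t_*$. Then, along a sequence with $t_0\to\infty$, the sets $4^{j_*}\hat U$ contain points tending to $0$. By (F1), a subsequence converges to an entire minimizing set $U_\infty$ with $0\in\overline{U_\infty}$. We may also assume that $s\to s_\infty\ge\frac14$ and $b_{j_*}\to b>0$.

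For $l\ge0$ put $\beta_l=b\,4^{-\mu l}$. The set $4^{-l}U_\infty$ is $C\beta_l$-flat in $Q_1$. By (13), its boundary points in $Q_1$ interior to the tube satisfy
$$|y-\beta_ls_\infty\psi|\le C\beta_l^{1+\theta}\hat\omega .$$
Since $\psi>0$ and $\beta_l\to0$, we obtain:

$(*)$ For every $c_1>0$, we have $F>0$ at all points $X\in\partial U_\infty$ with $\varrho\ge c_1|X|$ and $|X|$ sufficiently large.

Suppose $F<0$ somewhere on $\partial U_\infty$. Since $|F|\le C|X|^\kappa$, for every $R>0$ the function $F/(R^2+|X|^2)^\kappa$ attains a negative minimum on $\partial U_\infty$. By Lemma 1(ii), $\varrho\ge c(R+|X|)$ at the minimum point, with $c$ independent of $R$. In particular $|X|\ge cR$ there. For large $R$ this contradicts $(*)$.

Hence $\partial U_\infty$ misses $\{F<0\}$. Every point of $\{F<0\}$ is joined along a horizontal ray to distant points that lie outside $U_\infty$, by flatness. Therefore $U_\infty\subset E\times\mathbb R$.

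By $(*)$, the boundaries of these two sets differ. By (F4) they are disjoint. Since $0\in\mathbf C\times\mathbb R$, this gives $0\notin\overline{U_\infty}$, a contradiction. ∎

### 5.3. Conclusion

By Proposition 7 and (F2), a subsequence of $u_N$ converges smoothly to an entire solution $u$ of (1), and $u$ has order $\mu$. Let $U$ be its subgraph. For every $i\ge0$, the set $4^{-i}U$ is $K\varepsilon\lambda^{-i}$-flat in $Q_1$. Hence $R^{-1}U\to E\times\mathbb R$ in $L^1_{\rm loc}$ as $R\to\infty$. This proves Theorem B. ∎

## 6. The cones: proofs of Theorems A and C

In the two algebraic cases, $f$ is a harmonic homogeneous polynomial and we take
$$F=f|\nabla f|.$$
Harmonicity gives $\partial\{f>0\}=\{f=0\}$. By the Hopf lemma, the singular set of this cone is $Z=\{\nabla f=0\}$. By the Leibniz rule, (S1) follows from
$$|D^jf|\le C_jd^{1-j}|\nabla f|\ \ (j\ge0),\qquad|\nabla f|\ge c\,d^{\deg f-1},\qquad|\nabla F|\ge|\nabla f|^2. \tag{14}$$
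Since $\mathcal H^{n-1}(Z)=0$, inequality (S2) also shows that the cone is minimizing, by the usual subcalibration argument [DP, C].

### 6.1. Octonionic products

Let $f=f_k$ and $r_i=|x_i|$. By the composition law $|ab|=|a||b|$, the function $f$ is a linear form in $x_i$ of norm $\prod_{j\ne i}r_j$. So $f$ is harmonic and
$$|\nabla f|^2=\sum_i\prod_{j\ne i}r_j^2 .$$
Thus $Z$ is the set where at least two factors vanish.

At a given point, label the radii so that $r_1\le r_2\le\dots\le r_k$. Then $r_2\le d\le\sqrt2\,r_2$, and $|\nabla f|$ is comparable to $r_2\cdots r_k$. Multilinearity gives the first two bounds in (14).

We compute where all $r_i>0$. The resulting inequalities extend by continuity to the complement of $Z$. Put
$$\xi=\frac f{r_1\cdots r_k},\qquad S=\sum_i r_i^{-2},\qquad\sigma_i=\frac{r_i^{-2}}S,\qquad p_j=\sum_i\sigma_i^j .$$
In each variable $x_i$, the function $\xi$ is the cosine of the angle to a fixed direction. Therefore
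$$|\nabla\xi|^2=S(1-\xi^2),\qquad\Delta\xi=-7S\xi,\qquad\nabla\xi\cdot\nabla r_i=0 .$$

For $\alpha\ge1$ put $\beta=\alpha-1$ and
$$F_\alpha=f|\nabla f|^{\beta}=\xi e^h,\qquad h=\alpha\sum_i\log r_i+\tfrac\beta2\log S .$$
Let $W=e^{-h}\nabla F_\alpha=\nabla\xi+\xi\nabla h$ and $P=|\nabla h|^2$. Then
$$|W|^2=(1-\xi^2)S+\xi^2P,\qquad \operatorname{div}W=\xi(\Delta h-7S).$$
Expanding $|W|^2\operatorname{div}W-\frac12W\cdot\nabla|W|^2$ gives
$$|W|^3\operatorname{div}\frac W{|W|}=\xi S^2\big[(1-\xi^2)B_0+\xi^2B_1\big], \tag{15}$$
where
$$S^2B_0=S(\Delta h-6S-P)-\tfrac12\nabla h\cdot\nabla S,\qquad S^2B_1=P(\Delta h-7S)-\tfrac12\nabla h\cdot\nabla P .$$

Let $D_i=r_i\partial_{r_i}$. Then $D_i\sigma_j=2\sigma_i\sigma_j-2\sigma_j\delta_{ij}$ and $h_i:=D_ih=\alpha-\beta\sigma_i$. It follows that
$$P=S\sum_i\sigma_ih_i^2,\qquad\Delta h=S(6\alpha-4\beta p_2-2\beta p_3),\qquad-\tfrac12\nabla h\cdot\nabla S=S^2(\alpha p_2-\beta p_3).$$
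Hence
$$B_0=-(\alpha^2-6\alpha+6)+(2\alpha^2-5\alpha+4)p_2-(\alpha^2+\alpha-2)p_3. \tag{16}$$

**Proof of Theorem C(1).** Take $\alpha=2$, so that $F_\alpha=F$. Then $1\le h_i\le2$, and so $S\le|W|^2\le4S$. This gives the last bound in (14). By (16),
$$B_0=2+2p_2-4p_3\ge4(p_2-p_3).$$

Next,
$$D_iP=S\Big(-2\sigma_ih_i^2+4\sigma_i^2h_i-4\sigma_i\sum_j\sigma_j^2h_j\Big).$$
Put $v_i=\sigma_ih_i=1-(1-\sigma_i)^2$. Then
$$B_1=(6-4p_2-2p_3)\sum_i\sigma_ih_i^2-\sum_i\sigma_ih_i^2(1-v_i)-2\Big[\sum_i\sigma_iv_i^2-\Big(\sum_i\sigma_iv_i\Big)^2\Big].$$
The bracket is a variance, so it is at most $\sum\sigma_i(1-v_i)^2\le\sum\sigma_i(1-\sigma_i)^2$. Using $1\le h_i\le2$, we get
$$B_1\ge6-4p_2-2p_3-6\sum_i\sigma_i(1-\sigma_i)^2=8(p_2-p_3).$$

Finally, $p_2-p_3\ge\sigma_1^2(1-\sigma_1)\ge\sigma_2/k^2$, and $F/|\nabla F|=\xi/|W|$. So where $F\ne0$, (15) gives
$$\frac{|\nabla F|}{F}\operatorname{div}\frac{\nabla F}{|\nabla F|}\ge\frac{4(p_2-p_3)S^2}{|W|^2}\ge\frac{\sigma_2S}{k^2}\ge\frac1{k^2d^2}.$$
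This is (S2), with $\kappa=2k-1$. ∎

**Proof of Theorem A.** Theorem B gives a solution of order $1+\gamma$, and Lemma 2 gives $1+\gamma\le2k-1$.

For the lower bound take $\alpha=8/7$ in (16). Then
$$B_0=-\tfrac{22}{49}(1-2p_2+p_3)=-\tfrac{22}{49}\sum_i\sigma_i(1-\sigma_i)^2\le0 .$$
The level sets of $F_\alpha$ leave the cone with normal speed $w=|\nabla f|^{-8/7}$. Differentiating their mean curvature (15) at $\xi=0$ gives
$$Jw=-SB_0\,w\ge0 .$$
On the cone, $\eta=|\nabla f|^{-2}$, so $w\le C\eta$ for $|x|\le1$. By Lemma 3, $w\le C\psi$ for $|x|<\frac12$.

The degrees of $w$ and $\psi$ are $-8(k-1)/7$ and $-\gamma$. Letting $x\to0$ along a ray gives $\gamma\ge8(k-1)/7$. Hence $1+\gamma\ge(8k-1)/7$. ∎

### 6.2. Clifford cubics

**Proof of Theorem C(2).** Let $A_0,\dots,A_q$ be symmetric endomorphisms of $\mathbb R^{2\ell}$ with $A_iA_j+A_jA_i=2\delta_{ij}I$. The Hurwitz–Radon bound gives $\ell\ge q$. For $x=(y,z)\in\mathbb R^{2\ell}\times\mathbb R^{q+1}$, put
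$$P(y)=(\langle A_iy,y\rangle)_i,\qquad f=\langle z,P\rangle,\qquad R=|x|^2,\qquad G=|\nabla f|^2=|P|^2+4|y|^2|z|^2 .$$
The Clifford relations give harmonicity, the eigencubic identity and the quadratic trace formula of [T]:
$$\Delta f=0,\qquad D^2f(\nabla f,\nabla f)=8Rf,\qquad\Delta G=16\big(\ell|z|^2+(q+1)|y|^2\big)\ge16qR .$$
From $|f|\le|z||P|$ and $|P|\le|y|^2$ we also get $Rf^2\le G^2$.

On the unit sphere, $Z$ is the disjoint union of the submanifolds $\{y=0\}$ and $\{z=0,\,P=0\}$. The vectors $A_iy$ are orthogonal, so $G$ vanishes nondegenerately in the directions normal to each of them. Hence $d^2$ is comparable to $G/R$, and the first two bounds in (14) follow.

Put $h=\frac12\log G$ and $W=\nabla f+f\nabla h$, so that $\nabla F=G^{1/2}W$. In the rest of this proof, norms are operator norms and $C$ is an absolute constant. Polarizing $|f|\le|x|^3$ gives $|D^jf|\le C|x|^{3-j}$. Therefore
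$$|\nabla h|^2+|D^2h|\le CR/G,\qquad\nabla f\cdot\nabla h=8Rf/G,\qquad G\le|W|^2\le CG .$$
This gives the last bound in (14). It also gives
$$\big|\tfrac12W\cdot\nabla|W|^2\big|=\big|D^2f(W,W)+(W\cdot\nabla f)(W\cdot\nabla h)+fD^2h(W,W)\big|\le CR|f| .$$

The dimension enters only through the trace term in
$$\operatorname{div}W=f\Big(\frac{8R}G+\frac{\Delta G}{2G}-2|\nabla h|^2\Big).$$
Thus, where $f\neq0$,
$$\frac{|\nabla F|}{F}\operatorname{div}\frac{\nabla F}{|\nabla F|}=\frac{|W|}f\operatorname{div}\frac W{|W|}\ge(8q-C)\frac RG .$$
This is (S2) once $8q>C$. ∎

### 6.3. Isolated singularities

**Proof of Theorem C(3).** Let $\phi>0$ be the principal eigenfunction on the link. Strict stability means that $\gamma<n-3-\gamma$. Choose $\kappa$ so that $\kappa-1$ lies strictly between these numbers, and put $\eta_0=r^{1-\kappa}\phi$. Then $J\eta_0=-c\eta_0/r^2$.

Near the cone, define $F_0$ to equal $s$ on the normal graph of $s\eta_0$. This function is smooth and homogeneous of degree $\kappa$. The graph of $s\eta_0$ has mean curvature $cs\eta_0/r^2+O(s^2\eta_0^2/r^3)$. So $F_0$ satisfies (S2) in a narrow conical neighbourhood of the cone.

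It suffices to find, on each side of the cone, a smooth radial graph that has positive mean curvature for the normal pointing away from the origin and agrees near infinity with a level set of $F_0$. Indeed, homogeneity then extends $F_0$ to a function $F$ on $\mathbb R^n$, and (S1) and (S2) follow by compactness of the sphere.

We use Hardt–Simon [HS, Theorems 2.1 and 3.2]. Each side contains a smooth minimal radial graph $H$ with $x\cdot\nu_H>0$. Under our hypotheses, near infinity $H$ is the normal graph of $(c_H+o(1))r^{-\gamma}\phi$, where $c_H>0$. The corresponding derivative estimates follow from elliptic regularity.

For large $R$, let $H'$ be the graph of $c_HR^{\kappa-1-\gamma}\eta_0$ over $\{r\ge R/2\}$, on the same side of the cone. It has positive mean curvature. Over $\{R/2\le r\le2R\}$ it crosses $H$ transversally near $r=R$. It is farther from the cone than $H$ before the crossing and nearer after it.

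Since $x\cdot\nu_H$ is a positive Jacobi field on $H$, we can solve $J_Hv=-1$ on a large compact piece of $H$. Perturbing that piece by a small positive multiple of $v$ makes its mean curvature positive. It remains a radial graph transverse to $H'$.

Follow the perturbed $H$ up to the crossing, and follow $H'$ afterwards. Near the corner, the region on the side of the origin is the intersection of two strictly mean-convex regions with transverse boundaries. The standard rounding of such a corner, by a regularized maximum of the defining functions, preserves strict mean convexity and transversality to the radial field. This gives the required hypersurface. ∎
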